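# Nonlinear inviscid damping for a class of steady Euler flows without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear inviscid damping for the 2D Euler equations near spectrally stable steady flows in a bounded domain of arbitrary shape. The flow need not be parallel or circular, and its vorticity gradient need not be small. We assume that the vorticity varies only in finitely many bands of closed streamlines, across which the period is strictly monotone. Small Gevrey perturbations converge to a nearby steady flow at the rates $t^{-1}$ and $t^{-2}$ of the linear theory of shear flows, and the vorticity scatters.

## 1. Introduction

Let $D$ be a bounded connected domain in $\mathbb R^2$ or in $\mathbb T\times\mathbb R$, with boundary components $\Gamma_0,\dots,\Gamma_l$. We study the incompressible Euler equations

$$\partial_t\omega+V\cdot\nabla\omega=0,\qquad V=\nabla^\perp\psi,\qquad \Delta\psi=\omega,\qquad \psi|_{\Gamma_0}=0,\quad \psi|_{\Gamma_i}=\text{const}.\tag{1.1}$$

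The circulations along $\Gamma_1,\dots,\Gamma_l$ are conserved, and together with $\omega$ they determine $V$. We write $\mathcal Gf$ for the stream function with vorticity $f$ and zero circulations along these curves.

Smooth solutions are global, but little is known about their behaviour as $t\to\infty$. Arnold's method [1] gives Lyapunov stability of many steady flows without identifying a limit. One expects the vorticity to mix and the velocity to relax [23].

For Couette flow this relaxation was found by Orr [21] and Case [4]. Wei, Zhang and Zhao [24] proved it for the equations linearized at a monotone shear flow without eigenvalues. The velocity decays like $t^{-1}$, its normal component decays like $t^{-2}$, and the vorticity scatters. See [27, 25, 26] for other results on shear flows and [2, 13] for vortices. For general steady flows, Lin and Xu [17] obtained linear decay in a time-averaged sense. Dahne and Jia [6] recently obtained linear decay rates for the cellular flow $\cos x+\cos y$.

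The nonlinear problem was left as a challenge in [24]. After the work of Mouhot and Villani on Landau damping [20], Bedrossian and Masmoudi [3] had solved it for Couette flow in Gevrey classes. Some such regularity is needed [18, 7]. Later results cover Couette flow in a channel [10, 9], the point vortex [11], and monotone shear flows whose vorticity is constant near the walls [12, 19]. A different mechanism operates in unbounded channels [8].

All these nonlinear results concern parallel or circular flows. The symmetry is essential in their proofs, because it fixes the streamlines of the final state and separates the Fourier modes. Our goal is to remove it.

Fix $\sigma>1$. Let $G^\sigma$ be the Gevrey class of functions for which $\|f\|_{\sigma,\rho}=\sup_\beta\rho^{|\beta|}|\beta|!^{-\sigma}\|\partial^\beta f\|_{L^\infty}$ is finite for some $\rho>0$. Assume that $\partial D$ is of class $G^\sigma$. Let $\bar V=\nabla^\perp\bar\psi$ be a steady flow with vorticity $\bar\omega\in G^\sigma$. We assume:

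**(A1)** $\bar\omega$ is locally constant outside a set $\mathcal A\subset D$, which is a finite disjoint union of compact annuli filled by closed streamlines without stagnation points.

**(A2)** The frequency $v=2\pi/\text{period}$ of these streamlines satisfies $\nabla v\ne0$ on $\mathcal A$.

Near $\mathcal A$ we use $s=\log v$ and the angle variable $\theta\in\mathbb T$ as coordinates, so that $\bar V=v\partial_\theta$. With $\bar\gamma=d\bar\omega/d\bar\psi$, the linearized equation is

$$\partial_tw+v\partial_\theta(w-\bar\gamma\,\mathcal Gw)=0.\tag{1.2}$$

For $\operatorname{Im}z>0$ let

$$\mathcal K(z)p=\bar\gamma\sum_{k\neq0}\frac{kv}{kv-z}\,p_k(s)e^{ik\theta},$$

where $p_k$ are the Fourier coefficients in $\theta$. For real $z$ take the limit from above. The spectral assumption is:

**(A3)** If $\operatorname{Im}z\ge0$, the equation $p=\mathcal G\mathcal K(z)p$ has no nonzero solution in $H^1(D)$.

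**Theorem 1.1.** *Let $1<\sigma<51/50$ and assume (A1)–(A3). For all $\rho,A,\varepsilon>0$ there is $\varepsilon_0>0$ with the following property. Suppose that*

$$\operatorname{supp}(\omega_0-\bar\omega)\subset\mathcal A,\qquad \|\omega_0\|_{\sigma,\rho}\le A,\qquad\|\omega_0-\bar\omega\|_{L^2}\le\varepsilon_0 .$$

*Let $V$ solve (1.1) with initial vorticity $\omega_0$ and with the circulations of $\bar V$ along $\Gamma_1,\dots,\Gamma_l$. Then there is a smooth steady flow $V_\infty=\nabla^\perp\psi_\infty$ with $\|V_\infty-\bar V\|_{C^1}\le\varepsilon$ such that for all $t\ge0$:*

1. $\|V(t)-V_\infty\|_{L^\infty}\le\varepsilon\langle t\rangle^{-1}$;
2. $\|\psi(t)-\psi_\infty\|_{L^\infty}+\|V(t)\cdot\nabla\psi_\infty\|_{L^\infty}\le\varepsilon\langle t\rangle^{-2}$;
3. *there is a smooth function $\omega_+$ with $\|\omega(t)\circ\varphi_t-\omega_+\|_{L^\infty}\le\varepsilon\langle t\rangle^{-1}$, where $\varphi_t$ is the flow of $V_\infty$.*

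We add some remarks.

- The vorticity converges weakly to that of $V_\infty$. The streamlines of $V_\infty$ are selected by the whole evolution.
- For a monotone shear flow, (A3) is the absence of eigenvalues and embedded eigenvalues, as in [24]. Section 3 shows that (A1)–(A3) hold for flows with nonconstant vorticity in every doubly connected Gevrey domain. They also hold in curved channels, with $\bar\gamma$ not small.
- Assumption (A1) and the support condition are the analogues of the compact support assumptions in [12, 19]. We do not treat vorticity that varies at a wall, a stagnation point or a separatrix.
- The results [3, 12, 19] reach, or come arbitrarily close to, the Gevrey order $2$. Our range of $\sigma$ is much smaller, and we do not claim that it is sharp.

## 2. Sketch of the proof

Proofs for shear flows propagate regularity of the profile $\omega(t,s,\theta+vt)$. Here that profile is not uniformly smooth. The operator $\mathcal G$ couples the Fourier modes and produces all phases $e^{i(m\theta-nvt)}$. These phases are all annihilated by

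$$S=t\partial_t-\partial_s .$$

We therefore measure regularity with $Z=(S,\partial_\theta)$. Scaling fields go back to Klainerman [15], and a vector field method for linear damping appears in [26].

In Section 3 we derive a space-time estimate for (1.2) by Kato's method of smooth perturbations [14].

In Section 4 we construct moving coordinates. They replace the change of variables of [3], which only follows the mean shear. Ours are the action-angle variables of an almost steady flow, which moves approximately along the family of steady states described in [5]. This flow is built from the solution at times before $t/2$. Since our Gevrey weights grow with time, it is smoother than the solution at time $t$.

Section 5 sets up a bootstrap with two Gevrey norms. The high norm, estimated in Section 6, is allowed to grow. It controls the echoes. As in [3], the part of the vorticity that is not mixed receives extra weight, but here that part is simply measured in $H^{-2}$. The nonlinearity is small in $H^{-2}$ because it is a double divergence.

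The high norm shows that derivatives cost only a tiny power of $t$ in the low norm, which is estimated in Section 7. Without symmetry the nonlinearity has size $1/t$, which is not integrable. We remove its leading part by a normal form in the spirit of [22]. A local energy identity shows that the mean flow converges at the rate $t^{-2}$.

## 3. Spectrum of the linearized operator

We write as if $\mathcal A$ were one annulus. For several annuli, $\Sigma$ below is a finite union of cylinders and nothing else changes.

The coordinates $(s,\theta)$ are of class $G^\sigma$ and identify a neighbourhood of $\mathcal A$ with part of $\Sigma=\mathbb R\times\mathbb T$. The area form is $\bar J(s)\,ds\wedge d\theta$, and $\bar\psi_s=v\bar J$. In this neighbourhood fix nested annuli $\mathcal A\Subset\mathcal A_1\Subset\dots\Subset\mathcal A_5$ and a $G^\sigma$ cutoff $\zeta(s)$ equal to $1$ on $\mathcal A_5$. Extend $v=e^s$ from $\operatorname{supp}\zeta$ to $\mathbb R$, with $v'$ between two positive constants and with bounded higher derivatives.

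We write $\langle f\rangle$ for the mean in $\theta$, $f_{\ne}=f-\langle f\rangle$, $H^j=H^j(\Sigma)$ and $\|\cdot\|=\|\cdot\|_{L^2(\Sigma)}$. Put $\mathcal G_0=\zeta\mathcal G\zeta$. By Lemma 9.1, $\mathcal G_0$ has order $-2$ and its iterated commutators with $\partial_s,\partial_\theta$ satisfy Gevrey bounds.

**Lemma 3.1.** *The operators $1-\mathcal K(z)\mathcal G_0$ have uniformly bounded inverses on $H^{-1}$ for $\operatorname{Im}z\ge0$. The operator $p\mapsto p-\mathcal G_0(\bar\gamma p_{\ne})$ is invertible on every $H^j$.*

*Proof.* Let $H^j_k$ be the norm that $H^j$ induces on the $k$-th mode. Take $v$ as the variable. For nonreal $c$ the Fourier transform of $(v-c)^{-1}$ is bounded, and $\|\hat f\|_{L^1}\lesssim|k|^{-1/2}\|f\|_{H^1_k}$. Hence

$$\|f/(v-c)\|_{H_k^{-1}}\lesssim|k|^{-1}\|f\|_{H^1_k}.\tag{3.1}$$

Fix $k$. If $f,g\in H^1$, then $\bar\gamma fg$ is compactly supported and belongs to $C^{1/2}$. The Cauchy integral of such a function is controlled by its $C^{1/4}$ norm and is Hölder continuous up to the real axis. So the $k$-th component of $\mathcal K(z):H^1\to H^{-1}$ is compact, is norm continuous on $\operatorname{Im}z\geq 0$, and tends to $0$ as $z\to\infty$. By (3.1) the same holds for $\mathcal K(z)$.

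Both claims now follow from (A3) and the Fredholm alternative, since $\mathcal K(0)p=\bar\gamma p_{\ne}$. ∎

**Proposition 3.2.** *Suppose that $\langle G\rangle=0$ and*

$$\partial_tG+v\partial_\theta(G-\bar\gamma\mathcal G_0G)=F_1+\partial_\theta F_2\quad\text{on }[t_0,t_1]\times\Sigma .$$

*Then, uniformly in $t_0$ and $t_1$,*

$$\|G\|_{L^\infty_tL^2}+\|G\|_{L^2_tH^{-1}}\lesssim\|G(t_0)\|+\|F_1\|_{L^1_tL^2}+\|F_2\|_{L^2_tH^1}.$$

*Proof.* First let $\bar\gamma=0$, and put $U(t)=e^{-tv\partial_\theta}$. Plancherel's theorem in $(v,\theta)$ gives $\|\partial_\theta U(t)f\|_{L^2_tH^{-1}}\lesssim\|f\|$, because $\int k^2(k^2+(\xi-kt)^2)^{-1}dt=\pi$. This estimate and its dual bound every contribution except that of $F_2$ to $L^2_tH^{-1}$. That contribution has the Laplace symbol $(v-z/k)^{-1}$, and (3.1) bounds it.

In general let $G^0$ be the solution with $\bar\gamma=0$ and the same data and forcing. Then $G=G^0+\mathbf K\mathcal G_0G$, where $\mathbf K$ is the causal convolution in time with symbol $\mathcal K(z)$. By Lemma 3.1, $(1-\mathcal K(z)\mathcal G_0)^{-1}$ is bounded and analytic in the upper half-plane. It is therefore the symbol of a bounded causal operator on $L^2_tH^{-1}$. This bounds $G$ in $L^2_tH^{-1}$. Adding $v\bar\gamma\mathcal G_0G$ to $F_2$ gives the remaining bound. ∎

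**Remark 3.3.** Let $z\ne0$ be real and $p=\mathcal G\mathcal K(z)p$. Pair this equation with $\mathcal K(z)p$ and take the imaginary part. One finds that a sum of positive multiples of $\bar\gamma|p_k|^2$ over the critical layers $kv=z$ vanishes. Suppose that $\bar\gamma$ has one sign, or that the flow is a monotone shear flow, so that the modes decouple. Then each term vanishes, and $\mathcal K(z)p\in L^2$. In these cases (A3) says that (1.2) has no eigenfunction in $L^2(\mathcal A)$ with zero mean on each streamline.

**Remark 3.4 (examples).** (i) Let $D\subset\mathbb R^2$ be any doubly connected $G^\sigma$ domain. Let $\psi_0$ be harmonic, with two different constant boundary values. Let $\sum a_nz^n$ map a round annulus conformally onto $D$. The period of the streamline $|z|=r$ is proportional to $\sum n^2|a_n|^2r^{2n}$, which is strictly convex in $\log r$. So $\nabla v=0$ on at most one streamline.

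Take $f\in G^\sigma$ compactly supported in the interior of the range of $\psi_0$, away from that level. For small $\delta$, the solution of $\Delta\bar\psi=\delta f(\bar\psi)$ near $\psi_0$ satisfies (A1) and (A2). It satisfies (A3) because $\|\mathcal K(z)\|\lesssim\delta$.

(ii) Let $(b(y),0)$ be a shear flow on $\mathbb T\times[0,1]$ without eigenvalues or embedded eigenvalues. Assume that $b\in G^\sigma$, that $b,b'>0$, and that $b''$ has compact support in $(0,1)$. It solves $\Delta\psi=F(\psi)$ with $F'=b''/b$. The Dirichlet operator $\Delta-b''/b$ is invertible, because it annihilates the positive function $b$. By the implicit function theorem the flow persists when the walls are slightly bent.

In the coordinates $(s,\theta)$, the operators $\mathcal G_0$ and $\mathcal K(z)$ depend continuously on the flow, uniformly in $z$. So (A3) persists by Lemma 3.1. No smallness of $b''$ is needed.

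## 4. Representation of the solution

From now on the initial time is $t=1$. Define the delayed average

$$\mathbb Ef(t)=\chi(t)\int\varrho(\mu)f(\mu t)\,d\mu .$$

Here $\varrho\in C_0^\infty(\frac14,\frac12)$ is nonnegative with integral $1$. The function $\chi\in G^\sigma$ equals $0$ for $t\le4$ and $1$ for $t\ge5$.

Suppose that functions $H(t,\cdot)$ on $D$ and $Q(t,s)$ are known up to time $t/2$. Put

$$h=\partial_t\mathbb EH,\qquad q=\partial_t\mathbb EQ,\qquad J_*=\bar J-\partial_s\big(v^{-1}\partial_s\langle\mathbb EH\rangle\big),$$

$$d=(d^s,d^\theta)=\frac{\zeta_1}{J_*}\Big(-v^{-1}\big(h_{\ne}+\partial_s\langle h\rangle\big),\ \partial_s\big(v^{-1}\partial_\theta^{-1}h_{\ne}\big)\Big).$$

The cutoff $\zeta_1(s)\in G^\sigma$ equals $1$ on $\mathcal A_3$ and is supported in $\mathcal A_4$. Define a diffeomorphism $\Phi$ of $D$ and functions $\psi_b,\omega_b$ by

$$\partial_t\Phi=d\cdot\nabla\Phi,\qquad(\partial_t-d\cdot\nabla)\psi_b=h,\qquad(\partial_t-\langle d^s\rangle\partial_s)\omega_b=q,$$

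with initial values $\mathrm{Id},\bar\psi,\bar\omega$. Finally set

$$p=\psi\circ\Phi-\psi_b,\qquad w=\omega\circ\Phi-\omega_b,\qquad H=p+\mathbb EH,\qquad Q=\langle w\rangle+\mathbb EQ.\tag{4.1}$$

This determines all these objects step by step in time. The functions $p,H,h$ satisfy the homogeneous boundary conditions of $\mathcal G$.

The operator $\partial_t-d\cdot\nabla$ is the time derivative at a fixed physical point. The Laplacian pulls back to $\Delta_\Phi=J^{-1}\operatorname{div}(\mathfrak a\nabla)$. Here $J\,ds\wedge d\theta$ is the pulled-back area form, $\mathfrak a$ is symmetric, and $\det\mathfrak a=1$. Both $J$ and $\mathfrak a$ evolve by the Lie derivative along $d$. In particular $\partial_tJ=\operatorname{div}(Jd)$.

In our bootstrap the total displacement in $s$ along all characteristics is small. Therefore $w$, $q$ and $\partial_s\omega_b$ stay supported in $\mathcal A_1$. On $\mathcal A_3$, direct substitution shows that

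$$J_*\qquad\text{and}\qquad\bar\psi+\langle\mathbb EH\rangle-\partial_s\langle\mathbb EH\rangle$$

solve the equations for $J$ and $\psi_b$. Hence $J$ and $\psi_b$ are independent of $\theta$ on $\mathcal A_2$, and there

$$\partial_s\psi_b=vJ .$$

So the background flow is exactly $v\partial_\theta$ on $\mathcal A_2$.

Introduce

$$\gamma=\frac{\partial_s\omega_b}{vJ},\qquad r=\Delta_\Phi\psi_b-\omega_b,\qquad Tp=\Delta_\Phi p-\gamma p_{\ne},\qquad\{f,g\}=f_sg_\theta-f_\theta g_s .$$

The residual $r$ and the coefficients of $\Delta_\Phi-\Delta$ are supported in $\mathcal A_4$. Since $d^s_{\ne}\,\partial_s\omega_b=-\gamma h_{\ne}$, we have

$$(\partial_t-d\cdot\nabla)r=Th-q,\tag{4.2}$$

and (1.1) becomes

$$\partial_tw+v\partial_\theta(w-\gamma p)+\mathcal N=0,\qquad\Delta_\Phi p=w-r,\tag{4.3}$$

$$\mathcal N=u\cdot\nabla w+q+\gamma h_{\ne},\qquad u=J^{-1}(-p_\theta,p_s)-d .$$

Let $\xi=w_{\ne}-\gamma p_{\ne}$. Since $t\partial_t=S+\partial_s$, we can rewrite (4.3) in the static form

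$$Tp=\langle w\rangle+\xi-r,\qquad v\xi_\theta=-t^{-1}(S+\partial_s)w-\mathcal N.\tag{4.4}$$

The next identities hold on $\mathcal A_2$. We always use them after multiplying by a cutoff that equals $1$ on $\mathcal A_1$.

**Lemma 4.1.** *(a) We have*

$$J^{-1}\{p,w\}=\sum_{|\beta|\le2}\partial^\beta\big(c_\beta(\nabla p,\nabla p)\big)+J^{-1}\{p,r\}.$$

*The coefficients of the quadratic forms $c_\beta$ are polynomials in $\mathfrak a$, $J^{\pm1}$ and their derivatives of order at most $2$.*

*(b) We have*

$$\partial_tQ=J^{-1}\partial_s\big[(vJ)^{-1}(\partial_te_1-\partial_se_2+e_3)\big]+\langle d\cdot\nabla w\rangle,$$

*where*

$$e_1=\partial_s\langle p\,(\mathfrak a\nabla p)^s\rangle-\tfrac12\langle\mathfrak a\nabla p\cdot\nabla p\rangle,\qquad e_2=t^{-1}\langle(Sp+p_s)(\mathfrak a\nabla p)^s\rangle,$$

$$e_3=-\partial_s\langle pp_\theta w\rangle+J\langle p\,(q+\gamma h_{\ne}-d\cdot\nabla w)\rangle+\langle p\,\partial_t(Jr)\rangle-J_t\langle pw\rangle-\tfrac12\langle\mathfrak a_t\nabla p\cdot\nabla p\rangle .$$

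*Proof.* Part (a) is the identity $U\cdot\nabla\operatorname{curl}U=\operatorname{curl}\operatorname{div}(U\otimes U)$ for divergence-free $U$, written in our coordinates.

For (b), the mean of (4.3) gives $\partial_tQ=J^{-1}\partial_s\langle p_\theta w\rangle+\langle d\cdot\nabla w\rangle$. Multiplying (4.3) by $p$ and averaging gives

$$v\langle p_\theta w\rangle=\langle p\,\partial_tw\rangle+\langle p\mathcal N\rangle .$$

Now substitute $Jw=\operatorname{div}(\mathfrak a\nabla p)+Jr$, and use

$$\langle p\,\partial_t\operatorname{div}(\mathfrak a\nabla p)\rangle=\partial_te_1-\partial_s\langle p_t(\mathfrak a\nabla p)^s\rangle-\tfrac12\langle\mathfrak a_t\nabla p\cdot\nabla p\rangle,\qquad\langle p\{p,w\}\rangle=-\partial_s\langle pp_\theta w\rangle .\qquad∎$$

## 5. Gevrey norms and the bootstrap

### 5.1. The norms

The fields $Z=(S,\partial_\theta)$ commute with $\partial_s$, $t\partial_t$ and $\langle\cdot\rangle$. They commute with $\mathbb E$ for $t\ge5$, and with multiplication by $tv$ on $\mathcal A_5$. We write $f_\alpha=Z^\alpha f$ and $n=|\alpha|$. Set

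$$\kappa=\tfrac1{50},\qquad\delta=\tfrac1{100},\qquad\nu=\tfrac{\delta}{110},\qquad N=t^\nu,\qquad\eta=\eta_n=(n+1)^{1+2\kappa},$$

$$\mu_n(t)=\lambda^{-n}\prod_{i=1}^ni^{1+\kappa}\min(i,N)^\kappa,\qquad M_n=e^N\mu_n,\qquad m_n=2^{\kappa n/2}\mu_n,$$

where $\lambda>0$ is small. For a norm $B$, define at each time the high and low norms

$$[\![f]\!]_{B,a}=\sup_\alpha\frac{\eta_n^a\|f_\alpha\|_B}{M_n},\qquad|f|_{B,a}=\sup_\alpha\frac{\eta_n^a\|f_\alpha\|_B}{m_n}.$$

We omit $a$ when $a=0$. In all norms, $p,H,h$ stand for $\zeta p,\zeta H,\zeta h$. The norms $L^\infty$ and $C^j$ are taken on $\mathcal A_4$.

Applying $Z$ lowers the index $a$ by one. Moreover $t\partial_t\log M_n\ge\frac{\kappa\nu}2(n+N)$. So for fixed $b$, large $T_0$ and $t\ge T_0$, the function $t^bM_n/(n+N)$ is increasing, and

$$\int_{T_0}^t\tau^bM_n(\tau)\frac{d\tau}\tau\lesssim\frac{t^bM_n(t)}{n+N(t)}.\tag{5.1}$$

For every fixed $A$ we also have

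$$M_n(t/2)\lesssim(t\eta)^{-A}M_n(3t/4),\qquad M_n(3t/4)\lesssim(t\eta)^{-A}M_n(t).\tag{5.2}$$

The next lemma is proved in the appendix.

**Lemma 5.1.** *(a) For $0\le a\le100$ we have $|fg|_{B,a}\lesssim|f|_{L^\infty,a}|g|_{B,a}$. For $|a|\le100$ we have*

$$[\![fg]\!]_{B,a}\lesssim|f|_{L^\infty,-10}[\![g]\!]_{B,a}+[\![f]\!]_{B,a}|g|_{L^\infty,-10}.$$

*Here $B=L^2$ or $L^\infty$. The same argument applies to other bounded products, such as $C^{|j|}\times H^j\to H^j$.*

*(b) $\displaystyle\sum_{1\le j\le n/2}\binom nj\eta_j^{10}m_jM_{n-j+1}\lesssim nM_n$.*

*(c) Let $L$ be $\mathcal G_0$, a fixed $G^\sigma$ function, or a power of $t$. Then $[Z^\alpha,L]f$ obeys the natural bound for $Z^\alpha Lf$ with an extra factor $C\lambda$, where $C$ does not depend on $\lambda$.*

*(d) Suppose that $|f|_B\le c$ and $[\![f]\!]_{B,-20}\lesssim c\,t^{20}$. Then $|f|_{B,100}\lesssim c\,t^\delta$.*

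*Parts (a) and (b) also hold with $M_n(3t/4)$ in place of $M_n(t)$.*

Part (d) is the link between the two norms. It says that a loss of derivatives in the low norm costs only $t^\delta$.

### 5.2. The bootstrap

Let $\Delta_\Sigma=\partial_s^2+\partial_\theta^2$, and put

$$K=K_0\eta_n^{1/7},\qquad R_n=(1-K^{-2}\Delta_\Sigma)^{-1},\qquad G^\alpha=tR_n(w_\alpha)_{\ne}.$$

We assume the following on $[1,t_1]$:

$$[\![w]\!]_{L^2}+\sup_\alpha\frac{\eta^{1/7}\|G^\alpha\|}{M_n}+t[\![\langle w\rangle]\!]_{H^{-2},1/7}+t^{-1}[\![(H,Q)]\!]_{L^2}\le\varepsilon,\tag{H}$$

$$|w|_{L^\infty}+t^{-1}|w_s|_{L^\infty}+t|\nabla p|_{L^\infty}+t^2\big(|p|_{L^\infty}+|w|_{H^{-2}}+|\mathsf DH|_{L^2}+|\mathsf DQ|_{H^{-2}}\big)\le\varepsilon.\tag{L}$$

Here $\mathsf Df=f(t)-f(\mu t)$, and the bound is required for all $\mu\in[\frac14,1]$ with $\mu t\ge1$.

The constants are chosen in this order: $\lambda$ small, $K_0$ large, $T_0$ large, $\varepsilon$ small, $\varepsilon_0$ small. Implicit constants do not depend on $T_0,\varepsilon,t_1$. Put

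$$\varepsilon'=\varepsilon(\varepsilon+T_0^{-\nu/10}).$$

We use the persistence of Gevrey regularity. A solution of (1.1) with data in $G^\sigma$ stays in $G^\sigma$ on bounded time intervals, with bounds depending only on the data bounds and the interval ([16]; see also [10] for vorticity that is constant near the boundary). The equation then gives $G^\sigma$ regularity in $(t,x)$.

On a bounded interval, the construction of Section 4 consists of finitely many time averages and linear transport equations, so it preserves this regularity. Since $\sigma<1+\kappa$, all our norms are finite and continuous in $t$.

As $\varepsilon_0\to0$, every quantity converges on $[1,T_0]$ to its value for $\bar V$. The convergence is in $C^\infty$, with bounded $G^\sigma$ norms. So we may assume that every norm of a perturbation below is at most $\varepsilon'$ on $[1,T_0]$, with any fixed weights in $t$ and $\eta$. It remains to improve (H) and (L) for $t\ge T_0$.

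### 5.3. Estimates of the coefficients

We say that $f$ is *slow of size $a(t)$* if

$$|f|_{C^{10},40}\lesssim\varepsilon a(t)\qquad\text{and}\qquad\|f_\alpha\|_{C^{10}}\lesssim\varepsilon M_n(3t/4).$$

Consider a term of Leibniz's formula in which more than half of the derivatives fall on a slow factor. By (5.2), it is bounded by $\varepsilon(t\eta)^{-20}M_n(t)$ times a low norm of the other factor. We call such terms *negligible*. A slow source term is negligible in the same sense.

**Lemma 5.2.** *The differences $\mathfrak a-\bar{\mathfrak a}$, $J-\bar J$ and $\gamma-\bar\gamma$ are slow of size $1$. Their time derivatives, and $h,q,d,r_t$, are slow of size $t^{-3+\delta}$. The residual $r$ is slow of size $t^{-2+\delta}$.*

*Proof.* We have $th=\int\varrho_1(\mu)H(\mu t)\,d\mu$ with $\int\varrho_1=0$. Applying $t\partial_t$ replaces $\varrho_1$ by another kernel with the same support and zero mean. Since $\partial_s=t\partial_t-S$, each derivative of $h$ in $s$ costs at most one derivative $S$ of $H$.

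By (L), (H) and Lemma 5.1(d), $|\mathsf DH|_{L^2,100}\lesssim\varepsilon t^{-2+\delta}$. This gives the low bound for $h$, even in $C^{20}$. The high bound follows from (H) and (5.2), with an extra factor $t^{-3}$. The same applies to $q$. Integration in time bounds $J_*-\bar J$, and then Lemma 5.1(a) bounds $1/J_*$ and $d$.

Let $f$ be $\mathfrak a-\bar{\mathfrak a}$, $J-\bar J$ or $\omega_b-\bar\omega$. It solves

$$f_t-d\cdot\nabla f=Bf+F,$$

with $\langle d^s\rangle\partial_s$ in place of $d\cdot\nabla$ in the last case. The matrix $B$ is linear in $\nabla d$, and $d,B,F$ carry a factor $\varepsilon t^{-5/2}$ in both bounds. Apply $\partial^\beta Z^\alpha$, $|\beta|\le15$, to $t$ times this equation, and integrate along characteristics.

In the commutators, $\nabla f$ obeys the same bounds as $Zf$. Indeed $f_s=t(d\cdot\nabla f+Bf+F)-Sf$, and $td$ is small. Let $W_n$ be first $m_n\eta_n^{-40}$ and then $M_n(3t/4)$. By Lemma 5.1, the right side is at most

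$$C\varepsilon(n+1)t^{-3/2}W_n\Big(1+\sup_{\alpha'}\|f_{\alpha'}\|_{C^{15}}/W_{|\alpha'|}\Big).$$

Also $\int_{T_0}^t(n+1)\tau^{-3/2}W_n(\tau)\frac{d\tau}\tau\lesssim W_n(t)$. Indeed, where $n\le2N(\tau)$ the factor $(n+1)\tau^{-5/2}$ is integrable, and elsewhere $\tau\partial_\tau\log W_n\gtrsim n$. Hence $f$ is slow of size $1$, in $C^{15}$. This bounds $\gamma-\bar\gamma$.

The same argument in $C^{12}$, applied to (4.2), shows that $r$ is slow of size $1$. The equations then give the bounds for the time derivatives.

Finally $r=w-\Delta_\Phi p$ and $p=H-\mathbb EH$. So (L) and Lemma 5.1(d) give $|r|_{H^{-2},100}\lesssim\varepsilon t^{-2+\delta}$. As for $h$, this bounds $\mathbb Er$ in $C^{10}$. The difference $r-\mathbb Er$ is bounded by integrating $r_t$. ∎

### 5.4. Elliptic estimates

Let $W^{-j}$ be the space of sums $\sum_{i\le j}\partial_s^iF_i$ with $F_i\in L^\infty_sL^2_\theta$. For functions supported in $\mathcal A_5$ we have $W^{-j}\subset H^{-j}$. By Sobolev embedding in $s$, for $j=1,2$,

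$$|f|_{W^{-j},a}\lesssim|f|_{H^{2/3-j},a+2}.\tag{5.3}$$

**Lemma 5.3.** *Let $f$ be supported in $\mathcal A_4$. Let $P$ solve $\Delta_\Phi P=f$ or $TP=f$, with the boundary conditions of $\mathcal G$. For $-2\le j\le0$, and up to negligible terms,*

$$[\![P]\!]_{H^{j+2},a}\lesssim[\![f]\!]_{H^j,a},\qquad[\![P_\theta]\!]_{L^2,a}\lesssim[\![(f,f_\theta)]\!]_{H^{-2},a}\qquad(|a|\le1).$$

*For $0\le a\le35$,*

$$|P|_{H^{j+2},a}\lesssim|f|_{H^j,a},\qquad|P|_{L^\infty,a}\lesssim|f|_{W^{-2},a+5},\qquad|\nabla P|_{L^\infty,a}\lesssim|f|_{W^{-1},a+5}.$$

*Proof.* For $T$, the equation reads

$$\zeta P-\mathcal G_0(\bar\gamma P_{\ne})=\mathcal G_0\big(f+(\gamma-\bar\gamma)P_{\ne}-(\Delta_\Phi-\Delta)P\big).$$

For $\Delta_\Phi$, drop the terms with $\gamma$ and $\bar\gamma$. Apply $Z^\alpha$ and use Lemma 3.1. The commutators are $O(\lambda)$ by Lemma 5.1(c). The slow coefficients give terms that are $O(\varepsilon)$ or negligible. After absorbing these we obtain the Sobolev bounds. Differentiating the equation in $\theta$ gives the bound for $P_\theta$, since $[\partial_\theta,\mathcal G_0]$ has order $-2$.

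On $\mathcal A_5$, the difference $\partial_s^2(\mathfrak a^{ss}P)-Jf$ is a sum of terms $\partial_s^i(c\,\partial_\theta^kP)$ with $i\le1$ and $k\le2$. The $L^2$ bounds for $P$ control these in $W^{-2}$. Two integrations in $s$ bound $\mathfrak a^{ss}P$ in $L^\infty_sL^2_\theta$, and one more derivative in $\theta$ gives the bound in $L^\infty$. For $\nabla P$, integrate $\partial_s(\mathfrak a^{ss}P_s)$ once and use the $H^1$ bound. ∎

## 6. Estimates in the high norm

### 6.1. The stream function

**Proposition 6.1.** *We have*

$$t[\![p]\!]_{H^1,-3/7}+t^2[\![(p,p_\theta)]\!]_{L^2,-6/7}+t^2[\![\langle w\rangle]\!]_{H^{-2},-6/7}\lesssim\varepsilon,\qquad t^2[\![\mathcal N]\!]_{H^{-2},-3/7}\lesssim\varepsilon'.$$

*Proof.* Let $\mathcal X$ and $\mathcal Y$ be the suprema over $[1,t_1]$ of the first two terms. Since $\|f\|_{H^{-2}}\le\|R_nf\|$, (H) and Lemma 5.3 give

$$[\![p]\!]_{H^2}+t[\![w]\!]_{H^{-2},1/7}+t[\![p]\!]_{L^2,1/7}\lesssim\varepsilon.\tag{6.1}$$

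Interpolating $H^1$ between $L^2$ and $H^2$ gives $\mathcal X^2\lesssim\varepsilon\mathcal Y$.

By (L), the low factor $\nabla p$ in Lemma 4.1(a) is $O(\varepsilon/t)$. The terms $\{p,r\}$ and $d\cdot\nabla w$ are smaller. To see this, use Lemma 5.2 and the fact that $w=\Delta_\Phi p+r$ is controlled in $H^{-1}$ by $\mathcal X/t$. Hence

$$t^2[\![\mathcal N]\!]_{H^{-2},-3/7}\lesssim\varepsilon\mathcal X+\varepsilon'.\tag{6.2}$$

Next consider Lemma 4.1(b). By (L) and (6.1),

$$t^2[\![e_1]\!]_{H^{-1},-6/7}\lesssim\varepsilon\mathcal X+\varepsilon',\qquad t^3[\![e_2]\!]_{L^2,-6/7}\lesssim\varepsilon\mathcal X+\varepsilon',$$

where we used $t[\![Sp]\!]_{L^2,-6/7}\lesssim\varepsilon$. In the first term of $e_3$ there is always a low factor $p$ or $p_\theta$, which is $O(\varepsilon t^{-2})$. Every other term has a slow factor of size $t^{-3+\delta}$. Writing $p\,d\cdot\nabla w=\operatorname{div}(pwd)-w\operatorname{div}(pd)$, we get

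$$t^3[\![e_3]\!]_{H^{-1},-6/7}+t^3[\![\langle d\cdot\nabla w\rangle]\!]_{H^{-2},-6/7}\lesssim\varepsilon(\mathcal X+\mathcal Y)+\varepsilon'.$$

Now $\langle w\rangle=Q-\mathbb EQ$ is an average of integrals of $\partial_tQ$ over subintervals of $[t/4,t]$. The term $\partial_te_1$ integrates exactly, up to a term with the factor $J_t$. Therefore

$$t^2[\![\langle w\rangle]\!]_{H^{-2},-6/7}\lesssim\varepsilon(\mathcal X+\mathcal Y)+\varepsilon'.\tag{6.3}$$

Finally, (4.4), (6.1) and (6.2) give $t^2[\![\xi_\theta]\!]_{H^{-2},-6/7}\lesssim\varepsilon+\mathcal X$. The same bound holds for $\xi$, which has zero mean. Lemma 5.3 for $T$ and (6.3) yield

$$\mathcal Y\lesssim\varepsilon+\mathcal X+\varepsilon\mathcal Y .$$

Together with $\mathcal X^2\lesssim\varepsilon\mathcal Y$, this gives $\mathcal X+\mathcal Y\lesssim\varepsilon$. ∎

### 6.2. The vorticity in $L^2$

By (4.3),

$$t^{-1}w_s=-v\partial_\theta(w-\gamma p)-t^{-1}Sw-u\cdot\nabla w-q-\gamma h_{\ne}.\tag{6.4}$$

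On the right, $t^{-1}w_s$ occurs only with the small coefficient $tu^s$. Lemma 5.1(a) and Proposition 6.1 therefore give

$$\|Z^\alpha(t^{-1}w_s)\|\lesssim\varepsilon M_{n+1}.\tag{6.5}$$

Sobolev embedding, with extra derivatives in $\theta$, now bounds $w$, $p$ and $\nabla p$ in the high $L^\infty$ norm, up to a factor $t\eta^{10}$. Then (6.4) bounds $t^{-1}w_s$ in that norm, up to a factor $t^2\eta^{11}$. So **Lemma 5.1(d) applies to every quantity in (L).**

Apply $Z^\alpha$ to $t$ times (4.3):

$$t(\partial_t+v\partial_\theta+u\cdot\nabla)w_\alpha=tv\partial_\theta(\gamma p)_\alpha-\big(t(q+\gamma h_{\ne})\big)_\alpha-\sum_{0<\beta\le\alpha}\binom\alpha\beta\Big[(tu^\theta)_\beta(w_\theta)_{\alpha-\beta}+(t^2u^s)_\beta(t^{-1}w_s)_{\alpha-\beta}\Big].$$

By (L), the low $L^\infty$ norms of $tu^\theta$ and $t^2u^s$, with index $-1$, are $O(\varepsilon)$. The terms with $|\beta|\le n/2$ are thus $O(\varepsilon^2nM_n)$, by (6.5) and Lemma 5.1(b).

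For $|\beta|>n/2$, the low factors $w_\theta$ and $t^{-1}w_s$ are $O(\varepsilon)$, and Proposition 6.1 bounds the velocity. These terms and the first two terms on the right are $O(\varepsilon\eta^{6/7}M_n)$.

Since $t|\operatorname{div}u|\lesssim\varepsilon$, the $L^2$ energy estimate gives

$$t\frac d{dt}\|w_\alpha\|\lesssim\varepsilon(\varepsilon n+\eta^{6/7})M_n .$$

Note that

$$\eta^{6/7}\lesssim(n+N)N^{-1/10}.\tag{6.6}$$

By (5.1) we conclude that

$$[\![w]\!]_{L^2}\lesssim\varepsilon'.\tag{6.7}$$

### 6.3. The vorticity in $H^{-2}$

The mean satisfies $t\partial_t\langle w_\alpha\rangle=-\langle(t\mathcal N)_\alpha\rangle$. Proposition 6.1 and (5.1) give

$$t\|\langle w_\alpha\rangle\|_{H^{-2}}\lesssim\frac{\varepsilon'\eta^{3/7}}{n+N}M_n.\tag{6.8}$$

This improves the third term of (H).

**Proposition 6.2.** *We have $\eta^{1/7}\|G^\alpha\|\lesssim(\varepsilon\varepsilon')^{1/2}M_n$.*

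*Proof.* Write $R=R_n$. By (4.3), $G=G^\alpha$ solves the equation of Proposition 3.2 with

$$F_1=t^{-1}G-t[R,v]\partial_\theta w_\alpha-R\big((t\mathcal N)_\alpha\big)_{\ne},\qquad F_2=tR\big(v(\gamma p)_\alpha\big)-v\bar\gamma\mathcal G_0G .$$

**Step 1. Estimate of $F_1$.** Since $\|Rf\|\le K^2\|f\|_{H^{-2}}$, Proposition 6.1 gives

$$t\|R(t\mathcal N)_\alpha\|\lesssim\varepsilon'\eta^{5/7}M_n .$$

Next, $[R,v]=\mathcal BR$ with $\mathcal B=K^{-2}R[\Delta_\Sigma,v]$. On $L^2$ we have $\|\mathcal B\|\lesssim K^{-1}$ and $\|\mathcal B\partial_s\|\lesssim1$. In the commutator term we substitute

$$t\partial_\theta w_\alpha=-v^{-1}\big((S+\partial_s)w_\alpha+(t\mathcal N)_\alpha\big)_{\ne}+t\partial_\theta(\gamma p)_\alpha .$$

Multiplication by $v^{-1}$ on the support is harmless by Lemma 9.2. With $\alpha'=\alpha+(1,0)$ we obtain

$$t\|F_1\|\lesssim\|G^\alpha\|+K^{-1}\|G^{\alpha'}\|+t\|R(t\mathcal N)_\alpha\|+K^{-1}t^2\|\partial_\theta(\gamma p)_\alpha\|\lesssim\varepsilon\eta^{5/7}M_n .$$

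Fix $t_2\in[T_0,t_1]$. All time integrals below are over $[T_0,t_2]$. By (5.1) and (6.6),

$$\eta^{1/7}\|F_1\|_{L^1_tL^2}\lesssim\varepsilon'M_n(t_2).$$

**Step 2. Estimate of $F_2$.** Put

$$\mathcal S=\sup_\alpha\frac{\eta^{1/7}\|G^\alpha\|_{L^2_tH^{-1}}}{M_n(t_2)},\qquad\mathcal S_0=\sup_\alpha\frac{\eta^{1/7}\|tR_n\langle w_\alpha\rangle\|_{L^2_tH^{-1}}}{M_n(t_2)} .$$

We have $\|Rf\|_{H^{-1}}\lesssim K\|f\|_{H^{-2}}$. Multiply (6.8) by the bound for $t^2\|\langle w_\alpha\rangle\|_{H^{-2}}$ in Proposition 6.1, and integrate in $dt/t$. This gives

$$\mathcal S_0^2\lesssim\varepsilon\varepsilon'\sup_n\frac{\eta^{13/7}}{(n+1)^2}\lesssim\varepsilon\varepsilon',$$

because $13(1+2\kappa)<14$.

Now use the elliptic equation in the form

$$p_\alpha=\mathcal G_0w_\alpha+[Z^\alpha,\mathcal G_0]w-Z^\alpha\mathcal G_0\big(r+(\Delta_\Phi-\Delta)p\big).$$

By Lemma 9.2, the operators here are bounded in the norms $\|R_n\cdot\|_{H^j}$, and commuting them with $R_n$ gains a factor $K_0^{-1}$. Passing from $R_n$ to $R_{n-j}$ costs only a fixed power of $1+j$, which the sums in Lemma 5.1 absorb.

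It follows first that $\eta^{1/7}\|tR_np_\alpha\|_{L^2_tH^1}\lesssim(\mathcal S+\mathcal S_0+\varepsilon')M_n(t_2)$. In $F_2$, the main term $tv\bar\gamma\mathcal G_0R(w_\alpha)_{\ne}$ cancels. What remains consists of the mean $\langle w_\alpha\rangle$, commutators with $R$, commutators with $Z^\alpha$, and terms with a slow coefficient. Hence

$$\frac{\eta^{1/7}\|F_2\|_{L^2_tH^1}}{M_n(t_2)}\le\big(C_0(\lambda+K_0^{-1})+C\varepsilon\big)\mathcal S+C(\mathcal S_0+\varepsilon'),$$

where $C_0$ does not depend on $\lambda$ or $K_0$.

**Step 3.** Apply Proposition 3.2 for each $\alpha$ and take the supremum. The term with $\mathcal S$ is absorbed, by the choice of $\lambda$, $K_0$ and $\varepsilon$. This proves the bound at time $t_2$. ∎

Finally, (4.1), (5.2) and (6.1) give $[\![(H,Q)]\!]_{L^2}\lesssim\varepsilon$, and hence $t^{-1}[\![(H,Q)]\!]_{L^2}\lesssim\varepsilon'$. Together with (6.7), (6.8) and Proposition 6.2, this shows that **(H) holds with $\varepsilon/2$.**

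## 7. Uniform estimates in the low norm

By Section 6.2, each quantity in (L) may be used with any index $a\le100$, at the price of a factor $t^\delta$.

**Step 1. The vorticity.** Let $\mathcal D=\partial_t+v\partial_\theta$. From (4.3),

$$|\mathcal N|_{L^\infty,35}+|\mathcal Dw|_{L^\infty,35}\lesssim\varepsilon t^{-1+2\delta}.\tag{7.1}$$

Since $\partial_s=t\mathcal D-S-tv\partial_\theta$, we have

$$\{p,w\}=(t\mathcal Dp-Sp)\,w_\theta-p_\theta\,(t\mathcal Dw-Sw).$$

Only the term $t\mathcal Dp\,w_\theta$ fails to be integrable in time. It is removed by the normal form $\tilde w=w+tJ^{-1}pw_\theta$, which satisfies

$$\mathcal D\tilde w=v\gamma p_\theta+d\cdot\nabla w-q-\gamma h_{\ne}+J^{-1}\Big[(Sp+p)w_\theta+p_\theta(t\mathcal Dw-Sw)+tp\,\partial_\theta\mathcal Dw-t\frac{J_t}Jpw_\theta\Big].\tag{7.2}$$

Every term on the right is $O(\varepsilon t^{-2+3\delta})$ in $|\cdot|_{L^\infty,30}$, and $|\tilde w-w|_{L^\infty,30}\lesssim\varepsilon t^{-1+2\delta}$. The fields $Z$ commute with $t\mathcal D$. Integrating along the characteristics of $\mathcal D$ from $T_0$, and then using (6.4), gives

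$$|w|_{L^\infty,30}+t^{-1}|w_s|_{L^\infty}\lesssim\varepsilon'.\tag{7.3}$$

The mean of (7.2) gives $|\mathsf D\langle w\rangle|_{L^\infty,30}\lesssim\varepsilon t^{-1+3\delta}$. Since $\partial_tQ=\partial_t\langle w\rangle+q$ and $\langle w\rangle=Q-\mathbb EQ$, it follows that

$$|\langle w\rangle|_{L^\infty,30}\lesssim\varepsilon t^{-1+3\delta}.\tag{7.4}$$

**Step 2. The velocity.** By Lemma 4.1(a) and (L), both $\mathcal N$ and $\langle w\rangle$ are $O(\varepsilon t^{-2+2\delta})$ in $|\cdot|_{H^{-2},30}$. Interpolation with (7.1) and (7.4) shows that they are $O(\varepsilon t^{-9/8})$ in $|\cdot|_{H^{-1/3},30}$. By (5.3) they obey the same bound in $|\cdot|_{W^{-1},28}$. So do $\gamma p_{\ne}$ and $r$.

By (4.4) and (7.3), $|\xi|_{W^{-1},28}\lesssim\varepsilon'/t$. Since $w=\xi+\gamma p_{\ne}+\langle w\rangle$, Lemma 5.3 for $\Delta_\Phi$ gives

$$|w|_{W^{-1},28}+|p|_{H^1,28}+|\nabla p|_{L^\infty,23}\lesssim\varepsilon'/t.\tag{7.5}$$

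**Step 3. The stream function.** Insert (7.5) in Lemma 4.1(a). The terms with $r,d,q,h$ decay faster than $t^{-5/2}$. So $|\mathcal N|_{W^{-2},20}\lesssim\varepsilon't^{-2}$, and (4.4) gives

$$|\xi|_{W^{-2},20}\lesssim\varepsilon't^{-2}.\tag{7.6}$$

In Lemma 4.1(b), the terms of $e_1$ and $e_2$ that are quadratic in $\nabla p$ are bounded by (7.5). Those containing $p$ or $Sp$ gain almost a power of $t$, by (L). Hence

$$t^2|e_1|_{W^{-1},20}+t^3|e_2|_{L^\infty,20}\lesssim\varepsilon'.$$

Also $e_3$ is $O(\varepsilon t^{-7/2})$ in $|\cdot|_{W^{-1},20}$, and $\langle d\cdot\nabla w\rangle$ is $O(\varepsilon t^{-7/2})$ in $|\cdot|_{W^{-2},20}$. Integration in time gives

$$|\mathsf DQ|_{W^{-2},20}\lesssim\varepsilon't^{-2}.\tag{7.7}$$

Let $\tau=\mu t$. Subtract the first equation of (4.4) at the times $t$ and $\tau$. Use (4.2), together with $\mathsf DH=\mathsf Dp+\int_\tau^th$ and $\mathsf DQ=\mathsf D\langle w\rangle+\int_\tau^tq$. We obtain

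$$T(t)\,\mathsf DH=\mathsf DQ+\mathsf D\xi+\big(T(\tau)-T(t)\big)p(\tau)+\int_\tau^t\Big[\big(T(t)-T(t')\big)h(t')-(d\cdot\nabla r)(t')\Big]dt'.$$

By Lemma 5.2, the coefficients of $T(\tau)-T(t)$ are $O(\varepsilon t^{-2+\delta})$. So the last two terms are $O(\varepsilon t^{-5/2})$ in $|\cdot|_{H^{-1},22}$, by (7.5) and Lemma 5.2. Now (5.3), (7.6), (7.7) and Lemma 5.3 give

$$|\mathsf DH|_{L^2}+|\mathsf DH|_{L^\infty}\lesssim\varepsilon't^{-2}.$$

Since $p=H-\mathbb EH$, the same bound holds for $p$. It then holds for $w=\xi+\gamma p_{\ne}+Q-\mathbb EQ$ in $H^{-2}$.

Together with (7.3), (7.5) and (7.7), this shows that **(L) holds with $\varepsilon/2$.**

## 8. Proof of Theorem 1.1

The speeds $|u^s|\lesssim\varepsilon t^{-2}$ and $|d|\lesssim\varepsilon t^{-3+\delta}$ are integrable in time. This justifies the support properties used in Section 4. Also $J_*$ stays close to $\bar J$. By continuity, (H) and (L) hold for all $t\ge1$.

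For each fixed $\alpha$, (L) gives bounds without the factor $t^\delta$. The first part of the proof of Lemma 5.2 then gives, for every $j$,

$$\|(h,q,d)\|_{C^j}\le C_j\varepsilon t^{-3}.$$

### 8.1. Decay estimates

Consequently $\Phi$, $\omega_b$ and $\psi_b\circ\Phi^{-1}$ converge in every $C^j$ on $\mathcal A_4$, at the rate $\varepsilon t^{-2}$. Outside $\mathcal A_4$ the function $h$ is harmonic with homogeneous boundary conditions, so the convergence extends to $D$. Call the limits $\Phi_\infty$, $\omega_{b,\infty}$ and $\psi_\infty$.

Since $r\to0$, we have $\Delta\psi_\infty=\omega_{b,\infty}\circ\Phi_\infty^{-1}$. On $\Phi_\infty(\mathcal A_2)$, both $\psi_\infty$ and $\Delta\psi_\infty$ are functions of $s\circ\Phi_\infty^{-1}$. Outside $\Phi_\infty(\mathcal A_1)$, the function $\Delta\psi_\infty$ is locally constant. So $V_\infty=\nabla^\perp\psi_\infty$ is steady, and it is $O(\varepsilon)$-close to $\bar V$ in $C^1$.

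On $\mathcal A_4$ we have

$$\psi-\psi_\infty=p\circ\Phi^{-1}+O(\varepsilon t^{-2})\quad\text{in }C^1.$$

So (L) gives $|V-V_\infty|\lesssim\varepsilon/t$ and $|\psi-\psi_\infty|\lesssim\varepsilon t^{-2}$ there. On $\Phi(\mathcal A_2)$,

$$V\cdot\nabla\psi_\infty=-(vp_\theta)\circ\Phi^{-1}+O(\varepsilon t^{-2})=O(\varepsilon t^{-2}).$$

Outside a small neighbourhood of $\mathcal A_1$, the difference $\psi-\psi_\infty$ is harmonic and satisfies the boundary conditions of $\mathcal G$. By elliptic regularity it is $O(\varepsilon t^{-2})$ in $C^1$ outside a slightly larger neighbourhood. This proves statements 1 and 2.

### 8.2. Scattering

Let $f(t,s,\theta)=\tilde w(t,s,\theta+vt)$. For each fixed $\alpha$, (7.2) gives

$$\|\partial_tZ^\alpha f\|_{L^\infty}\le C_\alpha\varepsilon t^{-2}.$$

So each $Z^\alpha f$ converges uniformly at the rate $\varepsilon/t$. Since $\partial_s=t\partial_t-S$, the limit $f_\infty$ of $f$ is smooth. Moreover $|\tilde w-w|\lesssim\varepsilon/t$.

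On $\mathcal A_2$ we have $\varphi_t\circ\Phi_\infty(s,\theta)=\Phi_\infty(s,\theta+vt)$. Also $|\nabla\omega|\lesssim t$ and $|\Phi-\Phi_\infty|\lesssim\varepsilon t^{-2}$. Therefore

$$\omega(t)\circ\varphi_t=(\omega_{b,\infty}+f_\infty)\circ\Phi_\infty^{-1}+O(\varepsilon/t)\qquad\text{on }\Phi_\infty(\mathcal A_2).$$

Elsewhere $\omega(t)$ equals the locally constant function $\Delta\psi_\infty$. Shifting time by one and renaming $\varepsilon$ completes the proof. ∎

## 9. Appendix

### 9.1. Commutator estimates

**Lemma 9.1.** *For every integer $j$, the iterated commutators of $\mathcal G_0$ with $(\partial_s,\partial_\theta)$ satisfy*

$$\|\mathrm{ad}^\beta\mathcal G_0\|_{H^j\to H^{j+2}}\le C_j^{|\beta|+1}|\beta|!^\sigma .$$

*Proof.* Take a $G^\sigma$ cutoff $\tilde\zeta(s)$ equal to $1$ near $\operatorname{supp}\zeta$. For small $a\in\mathbb R^2$, consider the diffeomorphism $(s,\theta)\mapsto(s,\theta)+\tilde\zeta(s)a$ of $D$.

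Let $j\ge0$. Conjugating $\Delta$ by these maps gives a $G^\sigma$ family of isomorphisms from $H^{j+2}(D)$, with the boundary conditions of $\mathcal G$, onto $H^j(D)$. The inverses also form a $G^\sigma$ family. So the conjugate of $\mathcal G_0$ by the translation by $a$ is of class $G^\sigma$ in $a$. Its derivatives at $a=0$ are the commutators.

Negative $j$ follow by duality and interpolation. ∎

**Lemma 9.2.** *Let $L$ be an operator of order $k$ such that $[\Delta_\Sigma,L]$ has order $k+1$. Then, uniformly in $K\geq1$,*

$$\|[R_n,L]f\|_{H^{j-k}}\lesssim K^{-1}\|R_nf\|_{H^j},\qquad\|R_nLf\|_{H^{j-k}}\lesssim\|R_nf\|_{H^j}.$$

*For $n'\le n$,*

$$\|R_{n'}f\|_{H^j}\le\|R_nf\|_{H^j}\le(\eta_n/\eta_{n'})^{2/7}\|R_{n'}f\|_{H^j}.$$

*Proof.* We have $[R_n,L]=K^{-2}R_n[\Delta_\Sigma,L]R_n$, and $K^{-2}R_n:H^{i-1}\to H^i$ has norm $O(K^{-1})$. This gives the first two bounds. The last follows by comparing symbols. ∎

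### 9.2. Proof of Lemma 5.1

The sequence $\min(i,N)$ is nondecreasing in $i$. Hence

$$\mu_j\mu_{n-j}\le\binom nj^{-1-\kappa}\mu_n,\qquad\mu_j\mu_{n-j+1}\le\mu_1\mu_n\Big(n\Big/\binom nj\Big)^{1+\kappa}\quad(1\le j\le n).$$

For $1\le j\le n/2$ we have $\binom nj\ge2^{j-1}n/j$. In Leibniz's formula, the coefficients $\binom\alpha\beta$ with $|\beta|=j$ add up to $\binom nj$.

(a) For the low norm, use $\sum_j\binom nj^{-\kappa}\lesssim1$. For the high norm, put the factor with $j\le n/2$ derivatives in the low norm. The resulting series is bounded by $C\sum_j2^{-\kappa j/2}(1+j)^C$.

(b) By the second inequality above, the $j$-th term is at most $CnM_n\,2^{-\kappa j/2}j^C$.

If $M_n$ is evaluated at $3t/4$, the $j$-th term in (a) and (b) increases by at most the factor $(4/3)^{\kappa\nu j}\le2^{\kappa j/4}$. The series still converge.

(c) The $j$-fold commutators of $L$ with $Z$ are bounded by $C^jj!^\sigma$ times the size of $L$, by Lemma 9.1 in the case of $\mathcal G_0$. Also $\mu_{n-j}/\mu_n\le\lambda^j((n-j)!/n!)^{1+\kappa}$. So the sum over $j\ge1$ is bounded by $\sum_{j\ge1}(C\lambda)^j(1+j)^C\lesssim\lambda$.

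(d) We have $M_n/m_n=e^N2^{-\kappa n/2}$. If $n\ge C_1N$ with $C_1$ large, this factor absorbs $t^{20}\eta_n^{120}$, and we use the high bound. If $n\le C_1N$, then $\eta_n^{100}\lesssim N^{104}\le t^\delta$, and we use the low bound. ∎
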